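# A method for robust independent component analysis with heavy-tailed sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study independent component analysis in dimension $p$ when the sources are heavy-tailed and an adversary has replaced a fraction $\varepsilon$ of the observations. We give an estimator, based on semidefinite programming, that recovers the unmixing vector of every non-Gaussian source with error $O(\varepsilon)$. This rate is optimal. Neither the error nor the admissible $\varepsilon$ depends on $p$ or on the mixing matrix. The sources need not have moments, densities or distinct kurtoses, and any number of them may be Gaussian. If they have a bounded moment of some positive order, as Cauchy and other stable sources do, then the sample size and the running time are quasi-polynomial in $p$. The proof combines a sum-of-squares truncation argument for heavy-tailed linear forms with a Darmois–Skitovich theorem whose error is linear in the perturbation.

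## 1. Introduction

Independent component analysis (ICA) explains a random vector $x\in\mathbb R^p$ through the model
$$x=\Omega z+\mu,$$
where $\Omega$ is invertible and the sources $z_1,\dots,z_p$ are independent. The quantities of interest are the unmixing vectors, that is, the rows of $\Omega^{-1}$. Extreme observations enter in two ways: as outliers, and through the tails of the sources. The combination is difficult when $p$ is large. With Cauchy sources, a typical *clean* observation has a source value of order $p$, so extreme points cannot simply be discarded.

The classical robust solution diagonalizes two symmetrized scatter matrices [17, 20]. Heinonen and Virta [9] added sparsity to it and showed that the resulting method, SICS, does not break down unless one of its scatters does. They also describe the dilemma in choosing the scatters. $M$-estimators are easy to compute, but their breakdown point is at most $1/(p+1)$ [16], whereas the standard high-breakdown estimators are hard to compute [6]. Moreover, two scatters cannot separate identically distributed sources, and a breakdown point does not bound the error. This raises our main question. Can ICA be solved in subexponential time, with small error, under heavy tails and a dimension-free fraction of outliers?

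The two difficulties have been treated separately. For outliers, Lai, Rao and Vempala [15] obtained an error depending on the dimension and the condition number. Kothari and Steurer [14] removed both dependencies, assuming bounded moments of an order above four and non-Gaussian kurtoses. Their error is a fractional power of $\varepsilon$. Jia, Kothari and Vempala [11] reached the rate $O(\varepsilon)$, even in total variation, for uniform sources. For heavy tails, Anderson, Goyal, Nandi and Rademacher [2] solved ICA without outliers when the sources have a moment of order above one, or when $\Omega$ is orthogonal. All these algorithms run in polynomial time; see Appendix A. Efficient robust estimation without moments is also known for location [19] and for elliptical scatter [18]. We know of no subexponential ICA algorithm that tolerates a constant fraction of outliers when the sources are, for example, Cauchy.

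Our contributions are as follows.

- We answer the question affirmatively, with quasi-polynomial time and sample size under any fractional moment (Theorem 1 and Corollary 1).
- We obtain the optimal error $O(\varepsilon)$ (Theorem 2), with non-Gaussianity measured only by the Kolmogorov distance.
- We show how a low-degree sum-of-squares proof can truncate a heavy-tailed linear form in an unknown basis (Lemma 4). This is the main new tool.

We do not reach polynomial time, and the estimator is not intended for practical computation.

We use the approach of turning identifiability proofs into semidefinite programs [10, 14], and we round by polynomial reweighting [4, 5]. The closest technical precedent is the work of Bakshi, Kothari, Rajendran, Tulsiani and Vijayaraghavan [3], who certify anti-concentration in quasi-polynomial time for light-tailed product distributions.

Section 2 gives the background, Section 3 the method and its guarantees, and Section 4 a discussion. The longer proofs are in the appendices. We write $\|\cdot\|$ for the Euclidean norm. On $\mathbb R^n$ we also use $\langle a,b\rangle=n^{-1}\sum_ia_ib_i$ and its norm $\|\cdot\|_n$.

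## 2. Theoretical background

### 2.1. The model and measuring robustness

**Definition 1.** Let $F:(0,1]\to[1,\infty)$ be non-increasing and let $M\ge1$. The model $x=\Omega z+\mu$ is *of class* $(F,M)$ if, for an independent copy $z'$ of $z$ and all $j$ and $t$,
$$\Pr\{|z_j-z_j'|>F(t)\}\le t,\qquad \Pr(|z_j-z_j'|\ge1)\ge1/M.$$
A source is *$\Delta$-non-Gaussian* if its Kolmogorov distance from every non-degenerate normal law is at least $\Delta$.

These conditions only impose uniformity over $j$. Any finite collection of non-degenerate laws belongs to some class after rescaling, and any non-Gaussian law is $\Delta$-non-Gaussian for some $\Delta>0$.

**Definition 2.** An *$\varepsilon$-contamination* of a sample is obtained by replacing at most a fraction $\varepsilon$ of its points with arbitrary vectors, which may depend on the whole sample.

The coefficients of the sources in $w^\top x$ are given by $\Omega^\top w$. We therefore measure the error of $w$, as an unmixing vector for source $j$, by
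$$\operatorname{err}_j(w)=\Big\{\sum_{k\ne j}(\Omega^\top w)_k^2\Big\}^{1/2}\Big/\,|(\Omega^\top w)_j|.$$

### 2.2. Symmetrization and standardization

As with symmetrized scatter matrices [20], we work with differences. Put
$$h(t)=t/\sqrt{1+t^2},\qquad \tau_r(X)=\mathrm E\,h(X)^{2r},\qquad \kappa=1/(4M),\qquad q_0=\sqrt{\kappa/2}.$$
Let $\tau_r^0$ be the value of $\tau_r$ at the unique centered normal law with $\tau_1=\kappa$. Let $\mathcal P$ be the weakly compact set of symmetric laws with $\Pr\{|X|>F(t)\}\le t$ for all $t$.

**Lemma 1.** *There are $\lambda_j\in[q_0/F(\kappa/2),1]$ such that $S_j=\lambda_j(z_j-z_j')$ has its law in $\mathcal P$, $\tau_1(S_j)=\kappa$ and $\Pr(|S_j|\ge q_0)\ge\kappa/2$. Moreover, there are $r_0$ and $\Delta_0>0$, depending only on $F,M,\Delta$, such that every $\Delta$-non-Gaussian source satisfies*
$$\sum_{r\le r_0}\{\tau_r(S_j)-\tau_r^0\}^2\ge2\Delta_0.$$

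*Proof.* The continuous function $\lambda\mapsto\tau_1\{\lambda(z_j-z_j')\}$ is at least $2\kappa$ at $\lambda=1$, and it is at most $\lambda^2F(\kappa/2)^2+\kappa/2$. This gives $\lambda_j$. Also, $\kappa\le q_0^2+\Pr(|S_j|\ge q_0)$.

If the last claim failed, there would be a sequence of $\Delta$-non-Gaussian sources whose standardized differences converge weakly to a non-degenerate normal law. After centering at their medians, these sources are tight. Cramér's theorem says that independent summands of a normal variable are normal [12]. Hence every limit of the sources is a non-degenerate normal law. Weak convergence to such a law implies convergence in Kolmogorov distance, a contradiction. ∎

Given $2n$ observations, set $\tilde x_i=x_{2i-1}-x_{2i}$ and $A=\Omega\operatorname{diag}(\lambda_j^{-1})$. Then $\tilde x_i=AS_i$ for all but at most $2\varepsilon n$ indices, where the vectors $S_i=(S_{i1},\dots,S_{ip})^\top$ are independent copies of the vector of standardized sources.

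### 2.3. Sum-of-squares relaxations

Consider a system of polynomial constraints, with every inequality $f\ge0$ written as $f=t^2$ for a new variable $t$. We write $f\succeq0$ if $f$ is a sum of squares plus a polynomial combination of the constraints. Such an identity is called a *certificate*. We use the following standard rules.

- Sums and products of polynomials $\succeq0$ are $\succeq0$. Hence $0\preceq f\preceq g$ implies $f^2\preceq g^2$.
- For a number $t>0$, $f^2\preceq t^2$ implies $-t\preceq f\preceq t$.
- The Cauchy–Schwarz inequality has a certificate, by Lagrange's identity.
- If a univariate polynomial $P$ is non-negative on an interval and $f$ is certified to lie in that interval, then $P(f)\succeq0$ (Markov–Lukács theorem [21]).

A *pseudo-expectation of degree $d$* is a linear functional $\tilde{\mathrm E}$ on polynomials of degree at most $d$ that has $\tilde{\mathrm E}1=1$, is non-negative on squares, and vanishes on multiples of the constraints. Evaluation at a real solution is one example. Finding a pseudo-expectation is a semidefinite program.

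If $f\succeq0$ and $\tilde{\mathrm E}f>0$, the *reweighting* $\tilde{\mathrm E}_fg=\tilde{\mathrm E}(fg)/\tilde{\mathrm E}f$ is again a pseudo-expectation. Its degree is lower by the degree of the certificate.

## 3. Robust ICA with heavy tails

### 3.1. Algorithm

Let $K$ be a large constant, and define
$$T=F\{\varepsilon/(2p)\},\qquad \Lambda=KpT,\qquad m=\lceil\Lambda^2\rceil,\qquad \ell=\lceil\log^3\Lambda\rceil,$$
$$D=4\ell,\qquad n_0=(2mp)^D,\qquad d=\lceil\log^{13}\Lambda\rceil,\qquad L=F(\varepsilon).$$
Fix an odd polynomial $h_\varepsilon$ with $|h_\varepsilon|\le1$ and $|h_\varepsilon-h|\le\varepsilon$ on $[-L,L]$.

Our system describes a discretized IC model that fits most of the data. A *label* is a pair $(s,c)\in\{\pm1\}\times\{1,\dots,m\}$, consisting of a sign and a *cell*. In coordinate $k$ it stands for the value $sq_{kc}$, where $q_{kc}$ is a variable.

There are $n$ data rows and $n_0$ auxiliary rows. Row $i$ has one label in each coordinate $k$. It is encoded by variables $b_{iksc}$ that are idempotent and, as $(s,c)$ varies, have pairwise products zero and sum one. Put
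$$Y_{ik}=\sum_{s,c}b_{iksc}\,sq_{kc},\qquad y_i=\sum_{s}\sum_{c\le(1-\varepsilon)m}b_{i1sc}\,sq_{1c},\qquad u_i=h_\varepsilon(y_i),$$
and $u=(u_1,\dots,u_n)$. The remaining variables are $w\in\mathbb R^p$, $\Theta\in\mathbb R^{p\times p}$, row weights $\nu_i$, and $g_i,e_{ik}$ for $i\le n$. The system $\mathcal A$ imposes the following constraints.

**(A1)** $0\le q_{kc}\le\min[T,F\{(m-c+1)/m\}]$, and $q_{kc}\ge q_0$ for $c>(1-\kappa/4)m$.

**(A2)** $\nu_i=(1-\varepsilon)/n$ for $i\le n$, and $\nu_i\ge0$ for $i>n$. The labels are *$D$-wise uniform*: for every set $I$ of at most $D$ coordinates, including the empty set, and all labels $(s_k,c_k)$,
$$\sum_i\nu_i\prod_{k\in I}b_{iks_kc_k}=(2m)^{-|I|}.$$

**(A3)** $g_i^2=g_i$, $\ \sum_ig_i\ge(1-4\varepsilon)n$, $\ e_{ik}^2\le\Lambda^{-2}$, $\ w^\top\Theta=(1,0,\dots,0)$, and
$$g_i\{\tilde x_i-\Theta(Y_i+e_i)\}=0.$$

**(A4)** The moments $t_r=\sum_i\nu_iu_i^{2r}$ satisfy $|t_1-\kappa|\le10\varepsilon$ and $\sum_{r\le r_0}(t_r-\tau^0_r)^2\ge\Delta_0$.

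Thus $w$ extracts the first claimed source, which is required to be standardized and non-Gaussian.

> **Algorithm 1.** Begin with an empty list $\mathcal L\subset\mathbb R^n$.
>
> 1. Find a degree-$d$ pseudo-expectation $\tilde{\mathrm E}$ for $\mathcal A$ with the added constraints $|\langle u,\zeta\rangle|\le\kappa/2$, $\zeta\in\mathcal L$. If there is none, go to step 3.
> 2. Let $t=2\lceil\log^2\Lambda\rceil$. Consider all products $\omega=\prod_{a=1}^t(1+\sigma_au_{i_a})$ with $i_a\le n$, $\sigma_a=\pm1$ and $\tilde{\mathrm E}\omega>0$. Choose one that minimizes $\tilde{\mathrm E}_\omega\|u-\tilde{\mathrm E}_\omega u\|_n^2$. Add $\zeta=\tilde{\mathrm E}_\omega u$ to $\mathcal L$ and return to step 1.
> 3. For each $\zeta\in\mathcal L$, find a degree-$d$ pseudo-expectation $\tilde{\mathrm E}$ for $\mathcal A$ with the single added constraint $\langle u,\zeta\rangle\ge3\kappa/4$. If there is one, output $\tilde{\mathrm E}w$.

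### 3.2. Robustness of the estimate

**Theorem 1.** *For all $F,M,\Delta$ there are $\varepsilon_0,C_0>0$ such that, for every $\varepsilon\in(0,\varepsilon_0]$ and all $K\ge K_0(F,M,\Delta,\varepsilon)$, the following holds. Let $p\ge2$ and $n\ge n_0^3$, and draw $2n$ observations from a model of class $(F,M)$.*

*With probability at least $1-1/n$, for every $\varepsilon$-contamination of the sample, Algorithm 1 executes step 2 at most $p$ times and returns vectors $\hat w_1,\dots,\hat w_k$ satisfying*
$$\operatorname{err}_{j_a}(\hat w_a)\le C_0\,\varepsilon,\qquad a=1,\dots,k.$$
*Here $j_1,\dots,j_k$ are distinct and include all $\Delta$-non-Gaussian sources.*

The rate cannot be improved, regardless of the computing time.

**Theorem 2.** *Let $p\ge2$ and $0<\varepsilon<1/2$, and let all sources be standard Laplace. As $n\to\infty$, no estimator can, for every $\Omega$ and every $\varepsilon$-contamination, recover all unmixing vectors with error at most $\varepsilon/3$ with probability at least $2/3$.*

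*Proof.* Compare $x=z$ with the model in which $x_1=z_1+\varepsilon z_2$ and the other coordinates are unchanged. Their total variation distance is at most $\mathrm E|\varepsilon z_2|/2=\varepsilon/2$. Hence the two samples can be coupled so that, with probability tending to one, the first is an $\varepsilon$-contamination of the second. A vector with $\operatorname{err}_1\le\varepsilon/3$ in the first model has $\operatorname{err}_j\ge2\varepsilon/3$ for all $j$ in the second. The two success probabilities therefore sum to at most $1+o(1)$. ∎

We outline the proof of Theorem 1, which is given in Appendices B and C. The claimed source $w^\top\tilde x$ is a linear form in the true sources, and it is bounded on most rows. We delete those quantile cells of the true sources in which exceptional rows are over-represented. The deleted cells have total probability $O(\varepsilon)$, summed over *all* coordinates, and what remains has dimension-free moment bounds. Deletion is a logical disjunction over $p$ coordinates. We replace it by an inclusion–exclusion polynomial of degree $\ell$, which is accurate enough to suppress even the largest source values.

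Next, we split the truncated form into two independent parts $U$ and $V$, express $U$ in the *claimed* sources, and truncate again. All relevant variables now have bounded moments, so in the limit $K\to\infty$ they become genuine random variables. A Darmois–Skitovich argument then shows that $U$ or $V$ is of size $O(\varepsilon)$. As this holds for every split, a single true source dominates.

### 3.3. Computational aspects

We work with real numbers and, as is customary, charge $N^{O(1)}$ operations for solving a semidefinite program of size $N$. Bit complexity is not tracked. The system has $n^{O(1)}$ variables and constraints, so Algorithm 1 takes time $n^{O(d)}$. With $n=n_0^3=\exp\{O(\log^4\Lambda)\}$, this is $\exp\{O(\log^{17}\Lambda)\}$.

If $\mathrm E|z_j|^\alpha\le M$ for some $\alpha\in(0,1]$, Markov's inequality permits $F(t)=(2M/t)^{1/\alpha}$. Then $\log\Lambda=O(\log p)$, which gives the following.

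**Corollary 1.** *Suppose that $\mathrm E|z_j|^\alpha\le M$ and $\Pr(|z_j-z_j'|\ge1)\ge1/M$ for all $j$. For fixed $\alpha,M,\Delta$ and $\varepsilon\le\varepsilon_0$, the conclusion of Theorem 1 is attained with $\exp\{O(\log^4p)\}$ observations in time $\exp\{O(\log^{17}p)\}$.*

The exponents have not been optimized. The cost remains quasi-polynomial for tails as heavy as $\exp\{-(\log t)^a\}$, $0<a<1$, for which no moment of positive order exists.

## 4. Discussion

Sparse loadings, as sought in [9], can be obtained afterwards. Suppose that row $j$ of $\Omega^{-1}$ has $s$ non-zero entries, and scale its estimate so that $(\Omega^\top\hat w)_j=1$. Keeping the $s$ largest entries of $\hat w$ at most doubles its distance from that row. The relative Euclidean error is then at most $2C_0\varepsilon$ times the condition number of $\Omega$. Our method does not use sparsity to reduce the sample size.

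For sources of infinite variance, a small Euclidean error in the coefficients does not by itself make $\hat w^\top x$ close to a source. However, the vectors $\zeta\in\mathcal L$ estimate the transformed source values $h(S_{ij})$ directly, up to sign. By Lemma 6, their mean squared error can be made smaller than any prescribed constant by reducing $\varepsilon_0$.

The constants $\varepsilon_0$, $C_0$ and $K_0$ come from compactness arguments and are not explicit. The main remaining question is whether polynomial time and sample size suffice.

## Appendix A. Comparison table of ICA methods

| Method | Sources | Outlier fraction | Error | Time |
|---|---|---|---|---|
| SICS with $M$-scatters [9] | Distinct generalized kurtoses | At most $1/(p+1)$ | Finite bias | Iterative |
| Anderson et al. [2] | Moment of order $>1$, kurtosis condition | None | Arbitrarily small | Polynomial |
| Kothari and Steurer [14] | Moment of order $>4$, kurtosis condition | Constant | Fractional power of $\varepsilon$ | Polynomial |
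| Jia et al. [11] | Uniform | Constant | $O(\varepsilon)$ | Polynomial |
| Corollary 1 | Moment of order $>0$ | Constant | $O(\varepsilon)$ | Quasi-polynomial |

The errors in [2, 14] concern the columns of $\Omega$, and the error in [11] is in total variation.

## Appendix B. A Darmois–Skitovich theorem with linear error

Let $U$ and $V$ be independent. The Darmois–Skitovich theorem [12] says that if $a_1U+a_2V$ and $b_1U+b_2V$ are independent and all four coefficients are non-zero, then $U$ and $V$ are normal. Here and in this appendix, point masses count as normal. Earlier stability results, such as [8], bound the distance from normality. We instead need to bound the size of a summand.

**Theorem 3.** *Let $\mathcal Q$ be a weakly compact set of symmetric non-normal laws, and let $0<\delta<1/2$. There are $\gamma_0,C_\delta>0$ with the following property. Let $U,V,Y,R$ be symmetric random variables such that $U$ is independent of $V$, $Y$ is independent of $R$, and the law of $Y$ is in $\mathcal Q$. If $\beta\in\mathbb R$, $0<\gamma\le\gamma_0$ and*
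$$\Pr(Y=U+V,\ U=\beta Y+R)\ge1-\gamma,$$
*then one of the following holds:*

1. *$|\beta-1|\le\delta$ and $\Pr(|V|>C_\delta\gamma)\le\delta$;*
2. *$|\beta|\le\delta$ and $\Pr(|U|>C_\delta\gamma)\le\delta$.*

*Proof.* Otherwise, for each $k$ there is a counterexample with $C_\delta=k$ and $\gamma\le k^{-2}$. We suppress the index $k$ and pass to subsequences freely.

Independent symmetric summands of a tight sum are tight. Thus $U,V,\beta Y,R$ are tight, and $\beta$ is bounded. In the limit, $U+V$ is non-normal and independent of $(1-\beta)U-\beta V$, so $\beta\in\{0,1\}$. The hypotheses are invariant under $(U,V,\beta,R)\mapsto(V,U,1-\beta,-R)$, so we may assume that $b=1-\beta\to0$. In the limit, $V$ is then independent of $U+V$. This forces its characteristic function to equal one near zero, and hence $V\to0$ in probability.

Let $\varphi_U,\varphi_V,\varphi_Y,\varphi_R$ be the characteristic functions, which are real and even. Both $\varphi_U$ and $\varphi_Y$ converge locally uniformly to the characteristic function $\varphi$ of a law in $\mathcal Q$. Moreover,
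$$\sup_s|\varphi_V(s+t)-\varphi_V(s)|\to0\quad\text{locally uniformly in }t.\tag{1}$$

Since alternative 1 fails, $\Pr(|V|>k\gamma)>\delta$. Apply the inequality $\Pr(|V|>2/a)\le a^{-1}\int_{-a}^a(1-\varphi_V)$ with $a=2/(k\gamma)$. It shows that there is a first $s_*>0$ with $\varphi_V(s_*)=1-\delta/2$, and that $s_*\gamma\le2/k\to0$.

Computing $\mathrm E\,e^{i(tY+sV)}$ in two ways gives, uniformly in $s$ and $t$,
$$\varphi_U(t)\varphi_V(t+s)=\varphi_Y(t+bs)\varphi_R(s)+O(\gamma).\tag{2}$$
Taking $t=0$ and using continuity shows that $\varphi_R\ge1/2$ on $[0,s_*]$. Then (1) and (2) give $\varphi_Y(t+bs)-\varphi(t)\varphi_Y(bs)\to0$ uniformly for $s\in[0,s_*]$. If $bs_*$ stayed away from zero, we would obtain $\varphi(t)^2=1$ for all small $t$, which is impossible. Hence $bs_*\to0$.

Subtract (2) at $-s$ from (2) at $s$, and integrate over $s\in[0,s_*]$. The error is $O(s_*\gamma)=o(1)$. By (1),
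$$\int_0^{s_*}\{\varphi_V(s+t)-\varphi_V(s-t)\}\,ds=\int_{s_*-t}^{s_*+t}\varphi_V-\int_{-t}^t\varphi_V\to-\delta t.$$
Therefore, locally uniformly in $t$,
$$\int_0^{s_*}\varphi_R(s)\{\varphi_Y(t+bs)-\varphi_Y(t-bs)\}\,ds\to-\delta t\varphi(t).$$
Integrate this against a smooth compactly supported $f$, and move the shifts onto $f$. As $bs_*\to0$ and $\varphi_R>0$ on $[0,s_*]$, we get
$$a_k\Big\{\int\varphi f'+o(1)\Big\}\to\delta\int t\varphi(t)f(t)\,dt,\qquad a_k=2b\int_0^{s_*}s\varphi_R(s)\,ds.$$
Since $\varphi$ is not constant, some $f$ has $\int\varphi f'\ne0$, and so $a_k$ has a finite limit $a$. Thus $-a\varphi'=\delta t\varphi$ in the sense of distributions. This forces $a\neq0$ and $\varphi(t)=\exp\{-\delta t^2/(2a)\}$, contradicting the choice of $\mathcal Q$. ∎

## Appendix C. Proof of Theorem 1

Throughout, $\varepsilon$ is small, and $K$ is large in terms of $F,M,\Delta,\varepsilon$. The letter $C$ denotes constants depending only on $F$ and $M$, while $C_\varepsilon$ may also depend on $\Delta$ and $\varepsilon$. We write $\vartheta$ for any number bounded by $\Lambda^{O(\log\Lambda)}2^{-\ell}$. All limits as $K\to\infty$ are uniform in $p$, $n$ and the data.

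### C.1. The true labels

Write $S_{ij}=s^*_{ij}Q_j(t_{ij})$, where $Q_j$ is the quantile function of $|S_j|$, with $Q_j(0)=0$. The signs $s^*_{ij}$ and the numbers $t_{ij}\in(0,1)$ are independent and uniform. Define
$$c^*_{ij}=\lceil mt_{ij}\rceil,\qquad q^*_{jc}=\min[T,Q_j\{(c-1)/m\}],\qquad \bar S_{ij}=s^*_{ij}q^*_{jc^*_{ij}}.$$
The numbers $q^*_{jc}$ satisfy (A1), by Lemma 1. Also put
$$X^j_i=\bar S_{ij}1\{c^*_{ij}\le(1-\varepsilon)m\},\qquad u^j_i=h_\varepsilon(X^j_i).$$
Let $P_n$ be the empirical law of the true label vectors.

**Lemma 2.** *With probability at least $1-1/n$, both of the following hold.*

1. *At most $2\varepsilon n$ rows have $\max_j|S_{ij}-\bar S_{ij}|>1/\Lambda$.*
2. *There is a probability measure $\nu^*$ on at most $n_0$ label vectors such that $(1-\varepsilon)P_n+\varepsilon\nu^*$ is $D$-wise uniform.*

*Proof.* At most $\varepsilon m/(2p)+1$ cells have $Q_j(c/m)>T$. Among the others, $Q_j$ increases by more than $1/\Lambda$ across at most $T\Lambda$ cells. Together these form a fraction at most $\varepsilon/p$ of the cells. A union bound over $j$ and Hoeffding's inequality give the first claim, except with probability $e^{-2n\varepsilon^2}$.

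For the second claim we use a Fourier correction, in the spirit of [1]. Identify the label vectors with $\mathbb Z_{2m}^p$. At most $n_0$ characters depend on at most $D$ coordinates. By Hoeffding's inequality, all the non-trivial ones have empirical means of modulus at most $\varepsilon/n_0$, except with probability $4n_0\exp\{-n\varepsilon^2/(4n_0^2)\}$.

On this event, let $f$ be the part of the density of $P_n$ spanned by these non-trivial characters. Then $|f|\le\varepsilon$, so $1-(1-\varepsilon)f/\varepsilon$ is a probability density with the required property. Carathéodory's theorem reduces its support to $n_0$ points. For large $K$, the two failure probabilities sum to at most $1/n$. ∎

We assume this event from now on. Call a data row *good* if it is uncontaminated and $e_i^*=S_i-\bar S_i$ has all entries in $[-1/\Lambda,1/\Lambda]$. At least $(1-4\varepsilon)n$ rows are good.

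Under uniform labels, the mean of $h_\varepsilon(X^j)^{2r}$ is within $7r\varepsilon$ of $\tau_r(S_j)$. Use the true labels, with coordinate $j$ moved to the front and multiplied by $\sigma$. Lemmas 1 and 2 then give:

> **(S)** For each $\Delta$-non-Gaussian source $j$ and each $\sigma=\pm1$, the system $\mathcal A$ has a real solution with $u=\sigma u^j$.

**A common row space.** We now place the true and the claimed labels on a single weighted set of rows. Each data row has weight $(1-\varepsilon)/n$ and carries both of its label vectors. Each pair of an atom $a$ of $\nu^*$ and an auxiliary row $i$ is a further row, with weight $\nu^*(a)\nu_i$. It carries the true labels $a$ and the claimed labels of $i$.

A *row variable* assigns a polynomial to each row, and $\mathbb E$ denotes its weighted sum. We omit the row index. Modulo the constraints, both label systems are $D$-wise uniform under $\mathbb E$. As the further rows have total weight $\varepsilon$,
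$$-12\varepsilon\preceq\|u\|_n^2-\kappa\preceq12\varepsilon,\qquad \big|\|u^j\|_n^2-\kappa\big|\le12\varepsilon,\qquad |\langle u^j,u^k\rangle|\le2\varepsilon\quad(j\ne k).\tag{3}$$

On good rows, let $G=g\cdot1\{c_1\le(1-\varepsilon)m\}$, where $c_1$ is the first claimed cell. On all other rows, let $G=0$ and read $e$ and $e^*$ as zero. Then $G^2=G$ and $\mathbb E(1-G)\preceq11\varepsilon$. With $v=A^\top w$ and $B=A^{-1}\Theta$, (A3) gives
$$v^\top B=(1,0,\dots,0),\qquad G\{\bar S+e^*-B(Y+e)\}=0,\qquad GY_1=Gy.\tag{4}$$

**Coins.** A *family of coins* for one of the label systems is specified by polynomials $0\preceq P_{kc}\preceq1$. It consists of new symbols $\chi_1,\dots,\chi_p$ with $\chi_k^2=\chi_k$, which row variables may contain. We extend $\mathbb E$ by first writing a row variable as a multilinear polynomial in the coins and then replacing $\chi_k$ by $P_{kc_k}$. Here $c_k$ is the $k$th cell of the row in that system.

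This replacement, denoted by $\mathbb E_\chi$, preserves $\succeq$. Indeed, Parseval's identity for independent Bernoulli variables reads
$$\mathbb E_\chi f^2=\sum_I(\mathbb E_\chi\partial_If)^2\prod_{k\in I}P_{kc_k}(1-P_{kc_k}),$$
where $\partial_I$ is the iterated difference in the coins indexed by $I$. The same holds with two families. Under $\mathbb E$, the triples $(s_k,c_k,\chi_k)$ of one system are $D$-wise independent, and $s_k$ is a uniform sign independent of $(c_k,\chi_k)$.

### C.2. Truncation

If two quantities agree whenever no coin equals one, then $(1-N)f'^2\le f^2$, where $N$ is the sum of the coins. The next lemma gives a low-degree version of this inequality. Truncated inclusion–exclusion was used for stable linear forms under bounded independence in [13].

**Lemma 3.** *Let $\chi_1,\dots,\chi_t$ be the coins of at most two families, each having expected sum $\preceq10^{-3}$, and let $N=\sum_k\chi_k$. Let $H\succeq0$ be a polynomial. Suppose that $f-f'=\sum_k\chi_kf_k$, where the squares of the row variables $f,f',f_k$ are $\preceq\Lambda^{O(1)}H$. Then*
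$$\mathbb E(1-N)f'^2\preceq\mathbb Ef^2+\vartheta H.$$

*Proof.* Let $N_{a,k}$ be the elementary symmetric polynomial of degree $a$ in $\chi_1,\dots,\chi_k$. Put $N_*=N_{\ell,t}$, $\omega_k=\sum_{a\le\ell}(-1)^aN_{a,k}$ and $\omega=\omega_t$. Then
$$\omega_k=(1-\chi_k)\omega_{k-1}+(-1)^\ell\chi_kN_{\ell,k-1},\qquad \omega_k^2=\omega_{k-1}^2-\chi_k\omega_{k-1}^2+\chi_kN_{\ell,k-1}^2.$$
A polynomial in the coins with non-negative coefficients is $\succeq0$. Thus $\chi_kN_{\ell,k-1}^2\preceq N_*^2$. Telescoping gives first $\omega_k^2\preceq1+tN_*^2$, and then $\omega^2\succeq1-N-t^2N_*^2$. As $\omega$ is symmetric in the coins, the recursion also gives $\chi_k\omega^2\preceq N_*^2$ for every $k$. Insert these three bounds in
$$\omega^2f'^2=\omega^2f^2-\sum_k\chi_k\omega^2f_k(f+f')$$
to obtain $(1-N)f'^2\preceq f^2+\Lambda^{O(1)}HN_*^2$.

It remains to bound $\mathbb EN_*^2$. Let $N_a$ be the elementary symmetric polynomial of degree $a\le\ell$ in one family, and let $\lambda$ be the expected sum of that family. A set of size $j$ is the union of four subsets in $15^j$ ways. Hence $4\ell$-wise independence gives
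$$\mathbb EN_a^4\preceq\sum_{j=a}^{4a}(15\lambda)^j/j!\preceq2\cdot64^{-a}.$$
With $N_a'$ defined likewise for the other family, $N_*=\sum_aN_aN'_{\ell-a}$. By Cauchy–Schwarz, $\mathbb EN_*^2\preceq2(\ell+1)^28^{-\ell}\le2^{-\ell}$. ∎

**Lemma 4.** *Fix one of the label systems, and let $Z$ be its vector of values, so that $Z=\bar S$ or $Z=Y$. Let $\chi^\circ$ be an earlier, possibly empty, family of coins, with sum $N^\circ$ and $\mathbb EN^\circ\preceq10^{-3}$. Let $a$ be a vector of polynomials, and put $H=1+\|a\|^2$. Suppose that row variables $W,\psi$ and numbers $1\le L_1\le C_\varepsilon$ and $1\le\Psi\le C_\varepsilon\log^2\Lambda$ satisfy:*

1. *$G(a^\top Z-W)=\sum_k\chi^\circ_kf_k$, with $f_k^2\preceq\Lambda^{O(1)}$;*
2. *$W^2\preceq L_1^2(1+\psi)+3H/\Lambda$;*
3. *$1-G+N^\circ\preceq\psi\preceq\Lambda^{O(1)}$ and $\mathbb E\psi^2\preceq C\varepsilon$;*
4. *$\psi_{kc}:=m\,\mathbb E[\psi1\{c_k=c\}]\preceq\Psi$ for all $k,c$.*

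*Then there are coins $\chi_k$ for this system, with sum $N$, such that $\xi_k=(1-\chi_k)a_kZ_k$ satisfy*
$$\mathbb EN\preceq C\varepsilon,\qquad \|a\|^2\preceq CL_1^2,\qquad \sum_k\mathbb E\xi_k^{2r}\preceq(CL_1)^{2r}\quad(1\le r\le10\log\Lambda).$$

*Proof.* Let $P(t)$ be the probability that a binomial variable with $n_1=\lceil C\Psi\ell\rceil$ trials and success probability $t/\Psi$ is at least $3n_1/(20\Psi)$. This is a polynomial of degree at most $n_1$ with values in $[0,1]$ on $[0,\Psi]$. By Chernoff's bounds, $P\le2^{-\ell}$ on $[0,1/10]$ and $P\ge1-2^{-\ell}$ on $[1/5,\Psi]$. Define the coins by $P_{kc}=P(\psi_{kc})$. Then
$$P_{kc}\preceq10\psi_{kc}P_{kc}+\vartheta,\qquad \psi_{kc}(1-P_{kc})\preceq(1-P_{kc})/5+\vartheta.\tag{5}$$

*The deleted mass.* This step is a second-moment count, related to the intersection count in [11]. Put $\lambda=\mathbb EN$. Averaging (5) over $c$ and summing over $k$ gives $\lambda\preceq10\,\mathbb E\psi N+\vartheta$. By pairwise independence, $\mathbb EN^2\preceq\lambda+\lambda^2$. Squaring and using Cauchy–Schwarz, we get
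$$\lambda^2\preceq C\varepsilon(\lambda+\lambda^2)+\vartheta.$$
As $C\varepsilon\lambda\preceq\lambda^2/4+C^2\varepsilon^2$, it follows that $\lambda^2\preceq C\varepsilon^2$. Hence $\lambda\preceq C\varepsilon$.

*The variance.* Put $\xi=\sum_k\xi_k$, $\mathcal V=\mathbb E\xi^2=\sum_k\mathbb E\xi_k^2$ and $\Phi=\xi^2-\sum_k\xi_k^2$. Apply Lemma 3 with $f=GW$ and $f'=G\xi$. Since $G(1-N^\circ-N)\succeq1-\psi-N$, we obtain
$$\mathbb E(1-\psi-N)\xi^2\preceq2L_1^2+4H/\Lambda.$$
By (5), $\mathbb E\psi\xi_k^2\preceq\mathbb E\xi_k^2/5+\vartheta a_k^2$. Also $\mathbb EN\xi_k^2\preceq\lambda\,\mathbb E\xi_k^2$, because $\chi_k\xi_k=0$. Consequently,
$$0\preceq\mathcal V/2\preceq\mathbb E(\psi+N)\Phi+2L_1^2+5H/\Lambda.\tag{6}$$
Symmetry and four-wise independence give $\mathbb E\Phi^2\preceq2\mathcal V^2$, and so $\{\mathbb E(\psi+N)\Phi\}^2\preceq C\varepsilon\mathcal V^2$. Squaring (6) and absorbing this term yields
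$$\mathcal V^2\preceq C(L_1^4+H^2/\Lambda^2).$$
On the other hand, (A1) gives $\mathcal V\succeq q_0^2(\kappa/4-\lambda)\|a\|^2\succeq\|a\|^2/C$, so that $H^2\preceq2+C\mathcal V^2$. For large $K$ we conclude that $\mathcal V\preceq CL_1^2$ and $\|a\|^2\preceq CL_1^2$.

*Higher moments.* Fix $k$ and $c$, and write $q_{kc}$ for the value of this cell in the chosen system. Let $I=(1-\chi_k)1\{c_k=c\}$, so that $\mathbb EI=(1-P_{kc})/m$. Lemma 3, with $f'=IG\xi_k$ and $f=IG\{W-(\xi-\xi_k)\}$, gives
$$a_k^2q_{kc}^2\,\mathbb EI(1-\psi-N)\preceq2\,\mathbb EIW^2+2\,\mathbb EI(\xi-\xi_k)^2+\vartheta.$$
By (5) and independence,
$$\mathbb EI\psi\preceq\mathbb EI/5+\vartheta,\qquad \mathbb EIN\preceq\lambda\,\mathbb EI,\qquad \mathbb EI(\xi-\xi_k)^2\preceq\mathcal V\,\mathbb EI.$$
Hence $a_k^2q_{kc}^2\,\mathbb EI\preceq CL_1^2\,\mathbb EI+\vartheta$. Multiply this by powers of $a_k^2q_{kc}^2\preceq\Lambda^{O(1)}$, iterate, and sum over $k$ and $c$. For $r\le10\log\Lambda$, this gives $\sum_k\mathbb E\xi_k^{2r}\preceq(CL_1^2)^{r-1}\mathcal V+\vartheta$. ∎

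Let $\xi'$ be any sub-sum of $\sum_k\xi_k$, with its terms possibly restricted to given sets of cells. Expand its $2r$th power over the at most $(2r)^{2r}$ set partitions of $\{1,\dots,2r\}$. Only partitions into even blocks contribute, and therefore
$$\mathbb E(\xi')^{2r}\preceq(CL_1r)^{2r}\qquad(r\le10\log\Lambda).\tag{7}$$

We use Lemma 4 twice.

**First use: the true labels.** Take no earlier coins, and
$$a=v,\qquad W=y+e_1-v^\top e^*,\qquad \psi=1-G,\qquad \Psi=1,\qquad L_1^2=6L^2.$$
The hypotheses follow from (4), $y^2\preceq L^2$ and $\|e^*\|^2\le1/\Lambda$. Denote the resulting objects by $\chi^\circ_k,N^\circ,\xi_k^\circ$. We obtain $\|v\|^2\preceq C_\varepsilon$. For $J\subset\{1,\dots,p\}$, put
$$U=\sum_{k\in J}\xi^\circ_k,\qquad V=\sum_{k\notin J}\xi_k^\circ.$$

**Second use: the claimed labels.** Let $v_J$ be $v$ with its entries outside $J$ set to zero. Take
$$a=B^\top v_J,\qquad W=U+v_J^\top e^*-a^\top e,\qquad \psi=1-G+N^\circ+3U^2/L_1^2.$$
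By (4), $G(a^\top Y-W)=\sum_{k\in J}\chi_k^\circ Gv_k\bar S_k$, which is hypothesis 1. Hypothesis 2 follows from Cauchy–Schwarz. By (7), a sufficiently large new constant $L_1=C_\varepsilon$ gives hypothesis 3.

For hypothesis 4, let $r$ be the least even integer with $2^r\ge m$. Expansion over set partitions gives $\mathbb E(N^\circ)^r\preceq r^r$. Together with (7), this yields $\mathbb E\psi^r\preceq(C_\varepsilon r^2)^r$. Take $t=2C_\varepsilon r^2$ in the inequality $\psi\preceq t+\psi^r/t^{r-1}$. We obtain $\psi_{kc}\preceq t+mt2^{-r}\le2t$, as required.

Let $\chi_k,N,\xi_k$ be the objects from this second use, and put
$$R=\sum_{k\ge2}\xi_k,\qquad \beta_j=v_jB_{j1},\qquad \beta_J=a_1=\sum_{j\in J}\beta_j.$$
Then $\beta_J^2\preceq C_\varepsilon$, and (4) gives $\sum_j\beta_j=1$.

**Degrees.** In the first use, the coin probabilities have degree $O(\ell)$. Each monomial in Lemma 3 involves $O(\ell)$ coins, and (7) multiplies $O(\log\Lambda)$ of the resulting certificates. All these certificates thus have degree $O(\log^7\Lambda)$. In the second use, the coin probabilities and the certificate of $\mathbb EN\preceq C\varepsilon$ have degree $O(\Psi\ell^2)=O(\log^8\Lambda)$. The same count bounds all degrees by $O(\log^{12}\Lambda)=o(d)$.

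### C.3. Passing to random variables

Define $\eta_j=\langle u,u^j\rangle/\kappa$ and $\rho_j=\sum_{k\ne j}v_k^2$.

**Lemma 5.** *Let $\delta>0$ be small in terms of $F$ and $M$. If $\varepsilon$ is small in terms of $F,M,\Delta,\delta$, and $K$ is large, then every pseudo-expectation for $\mathcal A$ of degree at least $d/2$ has the following properties.*

1. *$\tilde{\mathrm E}\{(2\beta_J-1)^2-1\}^2\le C\delta$ for all $J$.*
2. *$\tilde{\mathrm E}(\beta_j^2-\eta_j^2)\le C\delta$ for all $j$.*
3. *Let $\sigma=\pm1$, and suppose that $\tilde{\mathrm E}f^2(\sigma\eta_j-1/2)\ge0$ for all $f$ of degree at most $d/10$. Then $\sigma\tilde{\mathrm E}v_j\ge1/2$ and $\tilde{\mathrm E}\rho_j\le C'\varepsilon^2$, where $C'$ depends only on $F,M,\Delta,\delta$.*

*Proof.* Fix $\delta$ and $\varepsilon$. Take any sequence of instances with $K\to\infty$, in which the dimension, the model, the data, $J$, $j$, $\sigma$ and $\tilde{\mathrm E}$ may all vary. For claims 2 and 3, take $J=\{j\}$. It suffices to prove the claims with strict inequalities in the limit along a subsequence.

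*The limit.* Let $\mathcal C$ be the set of cells with $(1-\kappa/4)m<c\le(1-\kappa/8)m$. These form at least a fraction $\kappa/10$ of all cells, and on them $q_0\le q^*_{kc}\le F(\kappa/8)$. Put
$$V_0=\sum_{k\notin J}\xi_k^\circ1\{c_k^*\in\mathcal C\},\qquad \Xi=(U,V,V_0,y,R,X^j).$$
Consider the countable list consisting of $\beta_J,v_j,\eta_j,\rho_j$ and $\mathbb EP(\Xi)$ for all monomials $P$. By (7) and Cauchy–Schwarz, each member is eventually certified to lie in a fixed bounded interval. Along a subsequence, $\tilde{\mathrm E}$ therefore converges on every polynomial in these quantities.

A normalized linear functional that is non-negative on all $f^2$ and all $f^2(C_i^2-t_i^2)$ is integration against a probability measure on $\prod_i[-C_i,C_i]$. This follows from the spectral theorem for commuting bounded operators [21]. The listed quantities thus become random variables in the limit. Any polynomial inequality among them that is certified up to an error $o(1)$ holds almost surely, since its integral against every square is non-negative.

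In particular, almost surely, $P\mapsto\mathbb EP(\Xi)$ is non-negative on squares, and its coordinate moments of order $2r$ are at most $(C_\varepsilon r)^{2r}$. By the multivariate Carleman theorem [21], such a functional is integration against a unique probability law on $\mathbb R^6$. This law has an exponential moment.

Fix a realization. Then $\beta_J,v_j,\eta_j,\rho_j$ are numbers, and $\Xi$ is a random vector with this law. Identities between moments determine the corresponding identities between laws. Hence:

- all components of $\Xi$ are symmetric;
- $U$ is independent of $V$, and $y$ is independent of $R$;
- $V-2V_0$ has the law of $V$;
- if $J=\{j\}$, then $X^j$ is independent of $V$.

By (A1), the law of $y$ is in $\mathcal P$. By (A4), $|\tau_1(y)-\kappa|\le12\varepsilon$ and $\sum_{r\le r_0}\{\tau_r(y)-\tau_r^0\}^2\ge\Delta_0/2$. For all small $\varepsilon$, these conditions place the law in one fixed compact set $\mathcal Q$ that contains no normal law.

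*The linear relations.* Let $Z$ be $y-U-V$ or $U-\beta_Jy-R$, or, if $J=\{j\}$, the difference $U-v_jX^j$. We claim that
$$\Pr(Z\ne0)\le C\varepsilon.\tag{8}$$
Before taking the limit, put $G'=G1\{c_j^*\le(1-\varepsilon)m\}$. By (4), there is a row variable $Z_0$, formed from $e$ and $e^*$, such that $Z_0^2\preceq C_\varepsilon/\Lambda$ and $G'(Z-Z_0)$ is a combination of coins as in Lemma 3. For a fixed polynomial $P$, apply that lemma with
$$f'=G',\qquad f=G'\{1-(Z-Z_0)P(\Xi)\}.$$
As $\mathbb E(1-N^\circ-N)G'\succeq1-C\varepsilon$, we obtain
$$\mathbb E\{1-ZP(\Xi)\}^2\succeq1-C\varepsilon-o(1).$$
Thus, almost surely, the limit law satisfies $\mathrm E\{1-ZP(\Xi)\}^2\ge1-C\varepsilon$ for all $P$ with rational coefficients, and hence for all $P$.

Polynomials are dense in $L^2$ of any finite measure with an exponential moment. Applying this to the law of $\Xi$ weighted by $Z^2$, we may approximate $1/Z$ on $\{Z\ne0\}$. The infimum of $\mathrm E\{1-ZP(\Xi)\}^2$ over $P$ is therefore $\Pr(Z=0)$, which proves (8).

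Theorem 3 now applies with $Y=y$, $\beta=\beta_J$ and $\gamma=C\varepsilon$. It shows that $\beta_J$ is almost surely within $\delta$ of $\{0,1\}$, proving claim 1. From now on $J=\{j\}$, and $\varepsilon$ is so small that $\gamma\le\delta$ and $C_\delta\gamma\le\delta$.

*Alternative 2 of Theorem 3.* Here $|\beta_j|\le\delta$ and $\Pr(|y-V|>\delta)\le C\delta$. As $V$ is symmetric and independent of $X^j$, we have $|\mathrm E\,h(y)h(X^j)|\le C\delta$. This expectation differs from $\kappa\eta_j$ by at most $C\varepsilon$. Hence $|\eta_j|\le C\delta$.

*Alternative 1 of Theorem 3.* Here $|\beta_j-1|\le\delta$ and $\Pr(|y-v_jX^j|>\delta)\le C\delta$. Both $\tau_1(y)$ and $\tau_1(X^j)$ are within $C\varepsilon$ of $\kappa$, so $|\tau_1(v_jX^j)-\tau_1(X^j)|\le C\delta$. Now
$$h(vt)^2-h(t)^2=\frac{(v^2-1)t^2}{(1+v^2t^2)(1+t^2)}$$
has constant sign in $t$, and $q_0\le|X^j|\le C$ with probability at least $\kappa/10$. It follows that $\big||v_j|-1\big|\le C\delta$, and then that $|\eta_j-v_j|\le C\delta$.

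The bounds on the cells in $\mathcal C$, together with $\mathbb EN^\circ\preceq C\varepsilon$, certify
$$\mathbb EV_0^2\succeq\rho_j/C,\qquad \mathbb EV_0^4\preceq C\rho_j^2.$$
By the Paley–Zygmund inequality, $\Pr(V_0^2\ge\rho_j/C)\ge1/C$. On the other hand, $2V_0=V-(V-2V_0)$ gives $\Pr(|V_0|>C_\delta\gamma)\le2\delta$. For small $\delta$, these two bounds force $\rho_j\le CC_\delta^2\gamma^2$.

In both alternatives $\beta_j^2-\eta_j^2\le C\delta$, which proves claim 2. Under the hypothesis of claim 3, $\sigma\eta_j\ge1/2$ almost surely. This excludes alternative 2, and alternative 1 gives $\sigma v_j\ge1-C\delta$ and the bound on $\rho_j$. ∎

### C.4. Rounding

**Lemma 6.** *Under the conditions of Lemma 5, each $\zeta$ produced in step 2 satisfies $\|\zeta-\sigma u^j\|_n^2\le C\delta^{1/4}$ for some $j$ and some $\sigma=\pm1$.*

*Proof.* First let $\tilde{\mathrm E}$ be any pseudo-expectation for $\mathcal A$ of degree at least $3d/4$, and put $s=\sum_j\beta_j^2$. Since $\sum_j\beta_j=1$, a uniformly random $J$ makes $2\beta_J-1$ a Rademacher sum with coefficients $\beta_j$. We use the fourth-moment identity familiar from the Friedgut–Kalai–Naor theorem [7]. Averaging claim 1 of Lemma 5 over $J$ gives
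$$\tilde{\mathrm E}(s-1)^2+2\,\tilde{\mathrm E}\Big(s^2-\sum_j\beta_j^4\Big)\le C\delta.$$
Both terms are non-negative. Hence $\tilde{\mathrm E}s$, $\tilde{\mathrm E}s^2$ and $\tilde{\mathrm E}\sum_j\beta_j^4$ are all within $C\sqrt\delta$ of one.

Apply claim 2 to the reweighting by $\beta_j^2$, for each $j$ with $\tilde{\mathrm E}\beta_j^2>0$, and sum. The other indices contribute zero, by Cauchy–Schwarz. We obtain
$$\tilde{\mathrm E}\sum_j\beta_j^2(1-\eta_j^2)\le C\sqrt\delta.$$

Put $\pi_{j\sigma}=\beta_j^2(1+\sigma\eta_j)^2$ and $\Pi=\sum_{j,\sigma}\pi_{j\sigma}$. By (3), $\eta_j^2\preceq2$. Thus $0\preceq\pi_{j\sigma}\preceq C_\varepsilon$ and $2s\preceq\Pi\preceq6s$. Furthermore,
$$\|u-\sigma u^j\|_n^2\preceq2\kappa(1-\sigma\eta_j)+24\varepsilon,\qquad \sum_\sigma(1+\sigma\eta_j)^2(1-\sigma\eta_j)=2(1-\eta_j^2).$$
It follows that
$$\tilde{\mathrm E}\Pi\ge1,\qquad \tilde{\mathrm E}\Pi^2\le C,\qquad \sum_{j,\sigma}\tilde{\mathrm E}\,\pi_{j\sigma}\|u-\sigma u^j\|_n^2\le C\sqrt\delta.\tag{9}$$

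Now let $\tilde{\mathrm E}$ be the pseudo-expectation from step 1. The weights with $\tilde{\mathrm E}\pi_{j\sigma}<1/(4p)$ have total mass at most $1/2$. By (9), some $\pi=\pi_{j\sigma}$ therefore has
$$\tilde{\mathrm E}\pi\ge1/(4p),\qquad \tilde{\mathrm E}_\pi\|u-\sigma u^j\|_n^2\le C\sqrt\delta.$$
Let $\Gamma=1+\langle u,\sigma u^j\rangle$, so that $0\preceq\Gamma\preceq2$. By (3), $\tilde{\mathrm E}_\pi\Gamma\ge1+\kappa-C\sqrt\delta$. The inequalities of Jensen and Lyapunov for powers of $\Gamma$ follow from univariate polynomial inequalities, so they hold for pseudo-expectations. They give
$$\frac{\tilde{\mathrm E}\Gamma^{t+1}}{\tilde{\mathrm E}\Gamma^t}\ge(\tilde{\mathrm E}\Gamma^t)^{1/t}\ge(4pC_\varepsilon)^{-1/t}\,\tilde{\mathrm E}_\pi\Gamma\ge1+\kappa-C\sqrt\delta,$$
where the last step uses $t\ge\log^2\Lambda$ and large $K$.

The polynomial $\Gamma^t$ is a convex combination of the products $\omega$ in step 2. To see this, draw the indices $i_a$ uniformly and give $\sigma_a$ the mean $\sigma u^j_{i_a}$, independently over $a$. Hence some $\omega$ has $\tilde{\mathrm E}_\omega\Gamma\ge1+\kappa-C\sqrt\delta$, and so $\tilde{\mathrm E}_\omega\|u-\sigma u^j\|_n^2\le C\sqrt\delta$.

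The product $\omega$ chosen by the algorithm consequently has $\tilde{\mathrm E}_\omega\|u-\zeta\|_n^2\le C\sqrt\delta$. Apply (9) to this $\tilde{\mathrm E}_\omega$. Using Cauchy–Schwarz and $\|u-\zeta\|_n^2\preceq4$, we get
$$\min_{j,\sigma}\|\zeta-\sigma u^j\|_n^2\le\sum_{j,\sigma}\tilde{\mathrm E}_\omega\pi_{j\sigma}\|\zeta-\sigma u^j\|_n^2\le C\sqrt\delta+2\,\tilde{\mathrm E}_\omega\Pi\|u-\zeta\|_n^2\le C\delta^{1/4}.\qquad∎$$

*Proof of Theorem 1.* Choose $\delta$ so small that Lemma 6 gives $\|\zeta-\sigma u^j\|_n\le\sqrt\kappa/20$. Then choose $\varepsilon_0$ and $K_0$ as required above. We say that such a $\zeta$ *belongs to* source $j$.

Reweighting preserves the constraints of step 1, so any two members of $\mathcal L$ satisfy $|\langle\zeta,\zeta'\rangle|\le\kappa/2$. By (3), they cannot belong to the same source. Step 2 is therefore executed at most $p$ times.

If $\zeta$ belongs to $j$ and $k\ne j$, then (3) gives $|\langle u^k,\zeta\rangle|\le\kappa/2$. By (S), step 1 remains feasible as long as some $\Delta$-non-Gaussian source has no member of $\mathcal L$. Thus every such source $j$ receives a member $\zeta$. As $\langle\sigma u^j,\zeta\rangle\ge3\kappa/4$, (S) also shows that step 3 is feasible for this $\zeta$.

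Finally, consider any output $\hat w=\tilde{\mathrm E}w$ of step 3, and let the corresponding $\zeta$ belong to $j$ with sign $\sigma$. By (3) and Cauchy–Schwarz, $\langle u,\zeta-\sigma u^j\rangle\preceq\kappa/10$. The added constraint therefore certifies $\sigma\eta_j\succeq1/2$. Claim 3 of Lemma 5 gives
$$|(A^\top\hat w)_j|\ge1/2,\qquad \sum_{k\ne j}(A^\top\hat w)_k^2\le\tilde{\mathrm E}\rho_j\le C'\varepsilon^2.$$
Since $(\Omega^\top\hat w)_k=\lambda_k(A^\top\hat w)_k$ and $1/C\le\lambda_k\le1$, we conclude that $\operatorname{err}_j(\hat w)\le C_0\varepsilon$. ∎
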